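\documentclass[runningheads,11pt]{llncs}
\usepackage{amsmath,amssymb}
\usepackage{algorithm}
\usepackage{algorithmic}
\usepackage[top=1in, bottom=1in, left=1in, right=1in]{geometry}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{A $(\frac{10}{9}+\eps)$-approximation algorithm for the maximum internal spanning tree problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{A $(\frac{10}{9}+\eps)$-approximation Algorithm for MIST}
\institute{}
\maketitle

\begin{abstract}
We study the problem of finding a spanning tree with as many internal vertices as possible. For every fixed $\eps>0$, we give a deterministic polynomial time algorithm with performance ratio $\frac{10}{9}+\eps$ on undirected simple graphs. The best previous ratio was $\frac{17}{13}$. The algorithm is a local search. Its analysis rests on a new bound: a solution that falls short of nine tenths of the optimum by a linear amount can be brought closer to an optimal tree, at no cost, in linearly many places. An example shows that $\frac{10}{9}$ is tight for the algorithm. As consequences, the ratio for Maximum Path Cover drops from $\frac76$ to $\frac{10}{9}+\eps$, and the ratio for $(1,2)$-TSP drops from $\frac87$ to $\frac{11}{10}+\eps$.
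\end{abstract}

\section{Introduction}

In the \emph{Maximum Internal Spanning Tree} problem (MIST), we are given a connected graph and look for a spanning tree with the largest number of vertices of degree at least two. The problem arises in the design of communication networks \cite{SW}. It contains the Hamilton path problem and is therefore NP-hard. Li and Zhu \cite{LZ} proved that it has no polynomial time approximation scheme unless P $=$ NP.

The first approximation algorithms for MIST used local search. Prieto and Sloper \cite{PS} obtained the ratio $2$, which Salamon and Wiener \cite{SW} then achieved in linear time. Salamon \cite{Sal} reached $\frac74$ on graphs without leaves, Knauer and Spoerhase \cite{KS} reached $\frac53$ on all graphs, and Li et al.\ \cite{LCCW} reached $\frac32$ with a deeper search. Li and Zhu \cite{LZ} bounded the optimum by a maximum triangle-free path-cycle cover and obtained $\frac43$. Chen, Harada and Wang \cite{CHW} refined their method to $\frac{17}{13}$, the best ratio known so far.

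For the vertex weighted version, Chen et al.\ \cite{CLWCW} gave the ratio $2$, and Zhang and Zhang \cite{ZZ} recently gave $\frac{10}{7}$. On the parameterized side, Fomin et al.\ \cite{FGST} found a kernel with $3k$ vertices, whose reduction rule we shall use.

An algorithm for MIST also approximates Maximum Path Cover \cite{LZ}, and through it $(1,2)$-TSP \cite{PY}. The best known ratios for these problems are $\frac76$ and $\frac87$, due to Berman and Karpinski \cite{BK}; see \cite{AMP} for a faster algorithm. Zhong \cite{Zhong} showed that neither their local search nor $k$-Opt can beat $\frac{11}{10}$ for $(1,2)$-TSP at any fixed depth.

In this paper, we approximate MIST to $\frac{10}{9}+\eps$ for every fixed $\eps>0$. This yields $\frac{10}{9}+\eps$ for Maximum Path Cover and $\frac{11}{10}+\eps$ for $(1,2)$-TSP. The running time is polynomial, but its exponent grows very quickly with $1/\eps$.

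The closest earlier work in method is the approximation scheme of Noguchi and Terao \cite{NT} for $2$-matchings without triangles and squares. In their analysis, the current solution is moved towards an optimal one in a bounded number of parallel rounds, and an improvement found at the end is traced back to a bounded improvement of the initial solution. We use the same plan and need two further ingredients. One is a charging argument that tells when the movement can stall; it produces the constant $\frac{10}{9}$. The other deals with connectivity, which cannot be checked locally: besides improving moves, our algorithm makes neutral moves that break up long paths at several scales.

Section~\ref{sec:pre} fixes the notation. Section~\ref{sec:bound} proves the bound on the number of internal vertices. Section~\ref{sec:reduce} reduces MIST to rooted graphs. Section~\ref{sec:alg} presents and analyses the algorithm and gives a tight example. Section~\ref{sec:cons} derives the consequences, and Section~\ref{sec:concl} lists what remains open.

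\section{Preliminaries}\label{sec:pre}

Graphs are undirected and simple. We write $i(T)$ for the number of internal vertices of a tree $T$, and $\opt(G)$ for its maximum over the spanning trees of $G$. Fix $\eps\in(0,1]$ and an integer $\Delta\ge3$, and put $M=\lceil 8/\eps\rceil$. \emph{Constants} and \emph{bounded} quantities depend only on $\eps$ and $\Delta$.

A \emph{rooted graph} is a connected graph with a distinguished vertex $\rho$ that is adjacent to five vertices of degree one. Its number of vertices is $n$. All its spanning trees are rooted at $\rho$, and a vertex counts as its own descendant. A \emph{guide} is a spanning tree in which every vertex other than $\rho$ has degree at most $\Delta$.

A \emph{state} is a pair $\sigma=(S,\tau)$ of edge sets such that $\tau\subseteq S$ and $\tau$ is a spanning tree. The \emph{status} of an edge is \emph{tree} if it is in $\tau$, \emph{extra} if it is in $S\setminus\tau$, and \emph{absent} otherwise. A \emph{$k$-change} alters the status of at most $k$ edges and yields a state. Degrees refer to $S$ unless we say otherwise. A vertex is a \emph{leaf}, \emph{inner} or a \emph{fork} if its degree is $1$, $2$ or at least $3$, respectively. The \emph{cost} $c(\sigma)$ is the number of leaves plus the number of extra edges.

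\begin{lemma}\label{lem:tree}
From a state $\sigma=(S,\tau)$ one can compute a spanning tree contained in $S$ with at most $c(\sigma)$ leaves.
\end{lemma}
\begin{proof}
Since $S$ is connected and $\rho$ is a fork, every cycle of $S$ contains a fork. Deleting an edge of the cycle at that fork creates at most one leaf. Repeat this $|S\setminus\tau|$ times. \qed
\end{proof}

The analysis compares states with a fixed guide $T$. A state is \emph{poor} if
\[ n-c(\sigma)<\tfrac{9}{10}\,i(T)-\eps n .\]
Edges of $S\cap T$ are \emph{green}, those of $S\setminus T$ are \emph{red}, and those of $T\setminus S$ are \emph{blue}. A vertex is \emph{ordinary} if it has degree $2$ in both $S$ and $T$. Such a vertex has equally many red and blue edges.

Give each edge $e\in T$ the weight $h(e)\in\{1,\dots,M\}$ that is congruent modulo $M$ to the depth of its lower end plus a fixed offset. A vertex is \emph{marked} if the edge to its parent in $T$ has weight $M$. We choose the offset so that at most $n/M$ vertices are marked.

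A \emph{thread} is a maximal path of $S$, possibly closed, whose interior vertices are inner. The threads partition $S$, and each has at most one extra edge.

\section{A bound for the number of internal vertices}\label{sec:bound}

We list some local configurations, called defects, and show that a poor state has linearly many of them. Section~\ref{sec:steps} explains how each can be removed. In this section, \emph{parent} and \emph{child} refer to $T$.

\subsection{Bars}

A \emph{bar} is a path $vp_1\dots p_mv'$ of tree edges, with $m\ge1$, in which $v,v'$ are forks, the $p_j$ are inner, and $vp_1$, $p_mv'$ are red. An edge of $S\cup T$ with exactly one end in $\{p_1,\dots,p_m\}$ is an \emph{exit}, and a blue edge with both ends there is a \emph{chord}. Write $q\sim q'$ if $S\cup T$ has a path from $q$ to $q'$ with vertex set $\{p_1,\dots,p_m\}$.

A \emph{side assignment} labels each exit \emph{left} or \emph{right}. It must label left the edge $vp_1$ and every exit whose outer end is an inner vertex joined to $v$ by a tree edge. The same holds for right and $v'$. In a state, the two components of $\tau-\{p_1,\dots,p_m\}$ give a side assignment. The bar is \emph{reducible} if every side assignment has a left exit at some $q$ and a right exit at some $q'$, not both red, with $q\sim q'$.

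\begin{lemma}\label{lem:bar}
\begin{itemize}
\item[$(1)$] A bar is reducible if $m=1$, or if $m\le4$ and all $p_j$ are ordinary.
\item[$(2)$] Suppose that a bar with $m=5$ is not reducible and all $p_j$ are ordinary. Let $i\in\{3,4\}$, let $p_{i-1}p_i$ be red and $p_ip_{i+1}$ green, and let the blue edge of $p_i$ be an exit to an inner vertex joined to $v$ by a tree edge. Then $i=3$, and $p_2p_1p_5p_4p_3$ is a path of $T$.
\end{itemize}
\end{lemma}
\begin{proof}
Fix a side assignment showing that the bar is not reducible. Call $p_j$ \emph{open} if it has a blue exit. The blue exits at $q$ are right if $q\sim p_m$, and left if $q\sim p_1$. Hence
\begin{equation}\label{eq:open}
\text{there are no open $q,q'$ with $q\sim p_m$, $q'\sim p_1$, and either $q=q'$ or $q\sim q'$.}
\end{equation}
In particular $p_1$ and $p_m$ are not both open.

(1) For $m\le2$ both are open. So let $m\in\{3,4\}$, and assume by symmetry that $p_1$ is not open. Then both $T$-neighbours of $p_1$ are among the $p_j$. We contradict (\ref{eq:open}), using that $T$ has no cycle.

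If $m=3$, then $p_2$ is open; take $q=q'=p_2$. For $m=4$ there are three cases.
\begin{itemize}
\item The $T$-neighbours of $p_1$ are $p_2,p_3$. If $p_2p_4\in T$, then $p_3$ is open; take $q=q'=p_3$, using $p_3p_1p_2p_4$ and $p_3p_4p_2p_1$. Otherwise $p_2$ and $p_4$ are open; take $q=p_2$, $q'=p_4$, using $p_2p_1p_3p_4$.
\item They are $p_2,p_4$. Then $q=p_3$ is open, and so is some $q'\in\{p_2,p_4\}$. Use the cycle $p_1p_2p_3p_4$.
\item They are $p_3,p_4$. Then $p_2$ is open; take $q=q'=p_2$, using $p_2p_3p_1p_4$ and $p_2p_3p_4p_1$.
\end{itemize}

(2) The vertex $p_i$ has no chord. Its exit is left, so $p_i\not\sim p_5$.

Let $i=4$, so that $p_5$ has exactly one blue edge. The path $p_5p_1p_2p_3p_4$ excludes the chord $p_1p_5$. The path $p_5p_2p_1p_3p_4$ shows that $p_1p_3$ and $p_2p_5$ are not both chords.

Suppose that $p_1$ is open. Then $p_5$ is not, so $p_3p_5$ or $p_2p_5$ is a chord. In the first case $p_1p_2p_3p_5p_4$ joins a right exit to a left one. In the second case $p_3$ is open, and $p_1p_2p_5p_4p_3$ contradicts (\ref{eq:open}) with $q=p_1$, $q'=p_3$.

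Suppose that $p_1$ is not open. Its $T$-neighbours are then $p_2,p_3$, so $p_2$ is open, and $p_2\sim p_5$ by $p_2p_1p_3p_4p_5$. By (\ref{eq:open}), $p_5$ is not open, so $p_3p_5$ is a chord. Now $p_2p_1p_3p_5p_4$ joins a right exit to a left one.

Thus $i=3$. The path $p_5p_4p_1p_2p_3$ excludes the chord $p_1p_4$. If $p_2p_5$ were a chord, then $p_1\sim p_3$, so $p_1$ would not be open and $p_1p_2p_5$ would be a triangle of $T$. As $p_1$ and $p_5$ are not both open, $p_1p_5$ is therefore a chord. The path $p_5p_1p_2p_4p_3$ excludes $p_2p_4$, so there is no other chord. If $p_1p_2$ or $p_4p_5$ were red, both its ends would be open, and the cycle $p_1\dots p_5$ would contradict (\ref{eq:open}). So both edges are green. \qed
\end{proof}

\subsection{Defects}

An ordinary vertex $x$ is \emph{loose at} a fork $z$ if $xz$ is a green tree edge and the other edge of $x$ in $S$ is red and is either extra or a tree edge to a fork. The other end $u$ of the blue edge of $x$ is its \emph{target}. We call $x$ \emph{ascending} if $u$ is its parent. In that case $x$ is the parent of $z$, so every fork has at most one ascending loose vertex.

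To \emph{shift} $x$ is to make $xz$ absent and $xu$ a tree edge. Here we shift formally: the result need not be a state, but degrees, colours, bars and loose vertices still make sense in it.

\begin{lemma}\label{lem:two}
In a state, two ascending loose vertices whose targets are not loose can be shifted one after the other, in such an order that each is loose when it is shifted.
\end{lemma}
\begin{proof}
Let $x_1,x_2$ be loose at $z_1,z_2$. Then $z_1\ne z_2$. Shifting $x_1$ leaves $x_2$ loose unless $x_2z_1$ is a red tree edge. If both orders failed, $z_1x_1z_2x_2$ would be a cycle of $\tau$. \qed
\end{proof}

A \emph{defect of depth $0$} has one of the following types. The paths in this list have at most $M+4$ edges.
\begin{itemize}
\item[(D1)] A leaf with a blue edge.
\item[(D2)] An unmarked loose vertex whose target is its child.
\item[(D3)] A green extra edge.
\item[(D4)] A red edge joining two forks.
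\item[(D5)] A path $p_0\dots p_k$ of $S$, with $k\ge1$, in which $p_0$ is a fork, the other vertices are inner, the first edge is red and the last edge is extra.
\item[(D6)] A path $vp_1\dots p_my$ of tree edges from a fork through inner vertices to a leaf, with $vp_1$ red, and a blue edge from $p_1$ to a vertex other than $p_2,\dots,p_m,y$.
\item[(D7)] A tree edge $xv$ and a blue edge $xu$, with $x,u$ inner and $v$ a fork, such that either $vu$ is a red tree edge, or $v$ has degree $3$ and $vp$, $pu$ are red tree edges for some inner vertex $p$.
\item[(D8)] A reducible bar.
\end{itemize}
A \emph{defect of depth $t\in\{1,2\}$} consists of $t$ successive shifts of ascending loose vertices with inner targets, together with a defect of type D4, D5, D6 or D8 that is present after the shifts and whose edge or path contains the targets. Its type is the type of the latter defect.

The \emph{edges of a defect} are those named in its description. They include the edge of the leaf in D1, the three edges of each loose vertex, and a blue edge at $p$ in D7. For a bar they include its exits, its chords, and the tree edges that restrict its side assignments. The presence of a defect depends only on the statuses of its edges and on $\min(\deg,5)$ at their ends.

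A defect has boundedly many edges. Unless it is a single edge, all its edges meet a set of boundedly many vertices of degree at most $3$ that is connected in $S\cup T$. Such vertices have at most $\Delta+3$ edges in $S\cup T$. Hence every edge belongs to boundedly many defects.

\subsection{Counting the defects}

A thread is \emph{good} if it has at most $M$ inner vertices, none of them marked, and contains no edge of a defect. Give every vertex $v$ the charge
\[
\omega(v)=[v\text{ internal in }T]+10\,[v\text{ leaf of }T]-10\,[v\text{ leaf of }S]+3(\deg_Tv-\deg_Sv),
\]
where a bracket is $1$ if its condition holds and $0$ otherwise. Give every thread with an extra edge the charge $-4$. Since $\sum_v(\deg_Sv-\deg_Tv)=2|S\setminus\tau|$, the total charge is
\begin{equation}\label{eq:total}
i(T)+10\,(n-i(T))-10\,c(\sigma)=10\Big(n-c(\sigma)-\tfrac9{10}\,i(T)\Big).
\end{equation}

We first apply one rule.
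\begin{itemize}
\item[(R1)] Every ascending loose vertex takes $1$ from its target and gives it to its own thread.
\end{itemize}
An inner vertex that pays under R1 is a \emph{receiver}. The charge left at an inner vertex is its \emph{value}. A vertex pays only to its children, so the values are as follows.
\begin{itemize}
\item An ordinary vertex has value $0$ if it is a receiver, and $1$ otherwise.
\item An inner vertex that is a leaf of $T$ has value $7$.
\item An inner vertex of degree $d\ge3$ in $T$ starts with $3d-5\ge4$ and pays at most $d-1$. Its value is at least $3$, unless $d=3$ and it pays twice, in which case its value is $2$.
\end{itemize}
The value of a thread is the sum of the values of its inner vertices.

\begin{lemma}\label{lem:good}
A good thread has the following properties.
\begin{itemize}
\item[$(1)$] If it has an extra edge, then this edge is red, its ends are inner non-receivers, and the first and last edges of the thread are green.
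\item[$(2)$] No red edge of the thread has both ends among the forks and receivers.
\item[$(3)$] Suppose that one edge of an inner vertex $p$ is extra or is a red edge to a fork. Then the other edge of $p$ is not a red edge to a receiver.
\end{itemize}
\end{lemma}
\begin{proof}
(1) D3, D4 and D5 show that the extra edge is red with inner ends, and that the end edges are green. If an end of the extra edge were a receiver, one shift would give D5.

(2) By (1) we may take a tree edge. Two forks give D4. A fork $v$ and a receiver give D7 if the paid vertex is loose at $v$, and D4 after one shift otherwise. Two receivers joined by a red tree edge are not loose, so they give D4 after two shifts.

(3) Let $u$ be such a receiver, paying $x$. If $p$ has an extra edge, shifting $x$ gives D5. Otherwise let $pv$ be the red edge to a fork. If $x$ is loose at $v$ and $v$ has degree $3$, we have D7. If not, shifting $x$ turns $vpu$ into a bar with $m=1$. \qed
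\end{proof}

An \emph{arm} is a path $zq_1\dots q_m$ of tree edges in a thread, starting with a green edge at a fork $z$, such that $q_m$ is inner and its other edge is extra or is a red edge to a fork.

A good thread $vp_1\dots p_5v'$ is \emph{special at $v$} if it is a bar with ordinary inner vertices, $p_2p_3$ is red, $p_2p_1p_5p_4p_3$ is a path of $T$, the fork $v$ has degree $3$, and the only receiver is $p_3$, which pays a vertex that is loose at $v$. Its value is $4$.

\begin{lemma}\label{lem:values}
The following hold in good threads.
\begin{itemize}
\item[$(1)$] The values of the inner vertices of an arm, together with what they take under R1, sum to at least $2$.
\item[$(2)$] A thread that starts with a red edge at a fork and ends at a leaf has value at least $3$.
\item[$(3)$] A thread that is a bar has value at least $5$, or is special.
\end{itemize}
\end{lemma}
\begin{proof}
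(1) By Lemma~\ref{lem:good}, $q_m$ is not a receiver. We may assume that all $q_j$ are ordinary. If $m=1$, then $q_1$ is loose. By D2 it is ascending, so it takes $1$. Let $m\ge2$. If $q_{m-1}$ is a receiver, it has a red edge. By Lemma~\ref{lem:good} this edge leads to an inner non-receiver other than $q_m$. So there are always two non-receivers.

(2) Let the thread be $vp_1\dots p_my$. By D1, $y$ is a leaf of $T$ with parent $p_m$, and $m\ge1$. The vertex $p_1$ is not a receiver, so we may assume that all $p_j$ are ordinary. By D6, $p_1$ has a blue edge to another $p_j$, and its parent is among the $p_j$. The only child of this parent is $p_1$, the only child of $p_m$ is $y$, and neither child is loose. So $p_1$, its parent and $p_m$ are three distinct non-receivers.

(3) Let the bar be $P=vp_1\dots p_mv'$. By Lemma~\ref{lem:bar}, $m\ge2$. The vertices $p_1,p_m$ are non-receivers, and no $p_j$ is loose.

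Suppose that some $p_j$ is not ordinary. We are done if $j\in\{1,m\}$ or if its value is at least $3$. Otherwise it has value $2$, at most one green edge, and hence a red edge. By Lemma~\ref{lem:good} this edge leads to a non-receiver other than $p_1,p_m$. This again gives $5$.

So let all $p_j$ be ordinary; we need five non-receivers. Call a receiver \emph{left} if its edge towards $v$ is red, and \emph{right} if its edge towards $v'$ is red. Every receiver is left or right. A receiver is \emph{tied to $v$} if it is left, pays a vertex loose at $v$, and $v$ has degree $3$. Define \emph{tied to $v'$} symmetrically. At most one receiver is tied to each end.

If $p_i$ is tied to $v$, then $i\ge3$ and $p_{i-1}$ is a non-receiver, by Lemma~\ref{lem:good}. So is $p_{i+1}$: either $p_ip_{i+1}$ is red, or $p_i$ is the only child of $p_{i+1}$.

Suppose that $p_i$ is tied to $v$ and $p_j$ to $v'$. If $i<j$, then $p_1,p_{i-1},p_{i+1},p_{j+1},p_m$ are five non-receivers. If $j<i$, then among the receivers from $p_j$ to $p_i$ there are two consecutive ones, the first right and the second left. Two shifts turn the path between them into a bar. By Lemma~\ref{lem:bar} it has at least five inner vertices, and none is a receiver.

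Suppose now that at most one receiver is tied. List $v$, the untied receivers and $v'$ in order, and regard $v$ as right and $v'$ as left. Some right member is followed immediately by a left one. Shift the vertices paid by the receivers among these two. The path $Q$ between them becomes a bar, because an end $v$ or $v'$ of $Q$ remains a fork by the definition of being tied. So $Q$ has at least five inner vertices, of which at most one is a receiver. If $Q\ne P$, then $p_1$ or $p_m$ is a further non-receiver.

The only case left is $m=5$ with a single receiver $p_i$, tied to $v$, say. Then $i\in\{3,4\}$. The edge $p_ip_{i+1}$ is green, since otherwise one shift gives a bar from $p_i$ to $v'$ with at most two inner vertices. By Lemma~\ref{lem:bar}(2), $P$ is special at $v$. \qed
\end{proof}

A special thread is one unit short. The next lemma finds this unit nearby.

\begin{lemma}\label{lem:special}
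Let $vp_1\dots p_5v'$ be special at $v$, with $p_3$ paying $x$. Suppose that $v$ has no blue edge and is not a leaf of $T$. Then the third edge of $v$ is green and leads to its only child. If the thread $Q$ containing this edge is good, then $Q$ has no extra edge, and
\begin{itemize}
\item[$(1)$] if $Q$ ends at a leaf, it has an inner vertex;
\item[$(2)$] if $Q$ ends with a red edge at a fork, its value is at least $3$.
\end{itemize}
\end{lemma}
\begin{proof}
The first assertion holds because $x$ is the parent of $v$ and $vp_1$ is red. After shifting $x$, the vertex $v$ is ordinary, $p_3$ is a fork, and the path $p_3p_2p_1v$ starts with a red edge and continues along $Q$. An extra edge in $Q$ would give D5. If $Q$ were a single edge to a leaf, the blue edge of $p_2$ would give D6.

For (2), let $Q=vq_1\dots q_mv''$. Since $q_m$ is not a receiver, we may assume that all $q_j$ are ordinary. Then $m\ge2$, as otherwise $q_1$ would give D2. Suppose that there are only two non-receivers, $q_m$ and $a$. By Lemma~\ref{lem:good}, every receiver is joined to $a$ by a red edge. So the sequence $q_1\dots q_m$ is one of
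\[ a\,q_m,\qquad a\,r\,q_m,\qquad r'a\,r\,q_m,\qquad r'a\,q_m, \]
where $r,r'$ are receivers.

In the first three cases, shift $x$, and also the vertex paid by $r$ if $r$ exists. We obtain a bar that starts at $p_3$, ends at $v''$ or $r$, and has four or five ordinary inner vertices $p_2,p_1,v,\dots$. It is not reducible. Its third inner vertex $v$ has the blue exit $vx$, and $xp_3$ is now a tree edge. By Lemma~\ref{lem:bar}, it has five inner vertices, and they form a path of $T$ from $p_1$ to $v$. Together with $vxp_3p_4p_5p_1$, this is a cycle of $T$, a contradiction.

In the last case $m=3$, and $q_1$ pays a vertex $x''$. This vertex is loose at $v''$, since otherwise shifting it gives the bar $q_1q_2q_3v''$. Shift $x$ alone. This gives the bar $p_3\,p_2p_1vq_1q_2q_3\,v''$; fix a side assignment showing that it is not reducible. The only blue edges of $p_1$, $v$ and $q_1$ are exits, and $vx$ is left while $q_1x''$ is right. The path $vp_1p_2q_3q_2q_1$ excludes the chord $p_2q_3$. So $q_3$ is open and its blue exits are left. By (\ref{eq:open}), $p_2$ is not open, so $p_2q_2$ is a chord. Now $q_1vp_1p_2q_2q_3$ joins a right exit to a left one, a contradiction. \qed
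\end{proof}

\begin{theorem}\label{thm:defects}
There is a constant $\delta_0>0$ such that every poor state has at least $\delta_0n$ defects of one type and one depth.
\end{theorem}
\begin{proof}
After R1, apply the following rules.
\begin{itemize}
\item[(R2)] Leaves and inner vertices hand their charge to their threads.
\item[(R3)] For each end of a thread that is a red edge at a fork, the thread pays $3$ to that fork.
\item[(R4)] Every fork other than $\rho$ pays $1$ to the thread along which $\tau$ leads from it towards $\rho$.
\item[(R5)] If a thread is special at $v$, then $v$ pays it $1$. If moreover $v$ has no blue edge and is not a leaf of $T$, then $v$ takes $1$ from the thread containing its third edge.
\end{itemize}
A fork with $b$ blue edges has at least $2b+9[\text{leaf of }T]$ after R4. At most one thread is special at it, so its final charge is nonnegative.

Consider a good thread. A leaf at its end has no blue edge and contributes $0$. If the thread has an inner vertex, its value is at least $1$: otherwise all its inner vertices are ordinary receivers, contrary to Lemma~\ref{lem:good}(2). Its final charge is nonnegative, as the following cases show.
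\begin{itemize}
\item \emph{It has an extra edge.} Its two arms cover the charge $-4$. It pays nothing under R3, and nothing under R5 by Lemma~\ref{lem:special}.
\item \emph{It ends at a leaf.} If its first edge is red, Lemma~\ref{lem:values}(2) covers R3. If that edge is green, Lemma~\ref{lem:special}(1) covers R5.
\end{itemize}
In the other cases it joins two forks in $\tau$ and gets $1$ under R4.
\begin{itemize}
\item \emph{Both end edges are red.} It is a bar, by D4. Lemma~\ref{lem:values}(3) and R5 supply the other $5$ that it needs.
\item \emph{Exactly one end edge is red.} Its arm supplies the other $2$, and Lemma~\ref{lem:special}(2) covers R5.
\item \emph{Both end edges are green.} If it pays twice under R5, then both end edges lead from the forks to their children. So it has an inner vertex and value at least $1$.
\end{itemize}

A leaf has charge at least $-7$ after R1, so every thread ends with at least $-4-6-2-7>-20$. By (\ref{eq:total}), a poor state has total charge below $-10\eps n$. Hence more than $\eps n/2$ threads are not good. At most $2n/M\le\eps n/4$ of them are too long or have a marked inner vertex. Each of the others contains an edge of a defect, and a defect has boundedly many edges. \qed
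\end{proof}

\section{Reducing a graph to a rooted one}\label{sec:reduce}

Theorem~\ref{thm:defects} allows an error proportional to $n$ and needs a guide of bounded degree. Two reductions take care of this. The first is the rule of Fomin et al.\ \cite[Section 3]{FGST}; the first outcome below is the case in which their rule consumes the whole graph.

\begin{lemma}[\cite{FGST}]\label{lem:kernel}
Let $G$ be a connected graph on $n\ge3$ vertices, given with an independent set of size at least $2n/3$. In polynomial time one can compute either a maximum internal spanning tree of $G$, or a smaller connected graph $G'$ and an integer $q\ge0$ with $\opt(G)=\opt(G')+q$. In the latter case, any spanning tree $T'$ of $G'$ can be turned in polynomial time into a spanning tree of $G$ with at least $i(T')+q$ internal vertices.
\end{lemma}

The non-root leaves of a depth first search tree are independent. So we can apply Lemma~\ref{lem:kernel} until $n<12$ or $\opt(G)\ge n/3-1\ge n/4$. Performance ratios are preserved.

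\begin{lemma}\label{lem:root}
From a connected graph $G$ on $n$ vertices one can compute in polynomial time a rooted graph $G'$ on at most $n+5$ vertices such that
\begin{itemize}
\item[$(1)$] $G'$ has a guide $T$ with $i(T)\ge\opt(G)-2-2n/(\Delta-2)$;
\item[$(2)$] any spanning tree $T'$ of $G'$ yields a spanning tree of $G$ with at least $i(T')-1$ internal vertices.
\end{itemize}
\end{lemma}
\begin{proof}
Start with a set $R$ consisting of one vertex. While some vertex has more than $\Delta-2$ neighbours outside $R\cup N(R)$, add it to $R$. In the end $|R|\le1+n/(\Delta-2)$. Identify $R$ to a vertex $\rho$, discard loops and repeated edges, and attach five new leaves to $\rho$.

(1) Root an optimal tree of $G$ in $R$, and delete the parent edges of the other vertices of $R$. This yields a spanning tree of $G'$ and loses at most $2|R|$ internal vertices. Let each internal vertex other than $\rho$ keep one chosen child, and reattach to $\rho$ those of its other children that are adjacent to $\rho$. No internal vertex is lost, and every vertex other than $\rho$ now has at most $\Delta-1$ children.

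(2) The edges of $T'$ give a forest of $G$ with the same degrees outside $R$. Extend it to a spanning tree. \qed
\end{proof}

\section{How to find a spanning tree in a rooted graph}\label{sec:alg}

In this section, \emph{child} and \emph{descendant} refer to the tree $\tau$ of a state. All states have $|S|\le2n$, because their cost is at most $n$. Only Section~\ref{sec:assemble} describes actions of the algorithm. The steps and rounds before it depend on $T$ and occur only in the analysis.

\subsection{Removal of defects}\label{sec:steps}

We measure how close a state is to the guide by
\[ \Phi=|S\setminus T|+|\tau\setminus T|\in[0,3n],\qquad \Psi=\sum_{e\in S\cap T}h(e)\in[0,Mn]. \]
A \emph{step} has a set of edges of $S\cup T$, whose ends form its \emph{support}. It also has a \emph{core}, which is a subset of the support that is connected in $\tau$ and avoids $\rho$. \emph{Executing} the step is a change that alters only edges of the step incident with the core. The change may depend on the whole tree $\tau$. We require that the step can be executed in every state in which its edges have the same statuses, its core has no further tree edge, and $\min(\deg,5)$ is the same on its support.

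\begin{lemma}\label{lem:steps}
For every $\delta>0$ there are $\delta_1>0$ and $D$ with the following property. Suppose that a state has $\delta n$ defects of one type and one depth $t$, and that no extra edge joins two forks. Then it has $\delta_1n$ steps with supports of size at most $D$, such that each edge belongs to at most $D$ steps and each vertex to at most $D$ cores. Executing a step has these effects.
\begin{itemize}
\item[$(1)$] Neither the cost nor $\Phi$ increases. Only edges of $T$ enter $S$. An edge that enters $\tau$ lies in $T$ or has two inner ends.
\item[$(2)$] If $t=0$, then $\Psi$ increases for the types D1 and D2, and $\Phi$ decreases for the other types.
\item[$(3)$] If $t\ge1$, then $\Phi$ decreases, or the step leaves on its own edges a defect of the same type and of depth $t-1$.
\end{itemize}
\end{lemma}
\begin{proof}
Except for D3 and D4 at depth $0$, each defect gives one step with the same edges.

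\emph{D2, and all defects of positive depth.} Let $x$ be the (first) loose vertex. Let it be loose at $z$, with target $u$ and red edge $xx'$. The core is $\{x\}$. If $u$ lies on the side of $z$ in $\tau-xz$, shift $x$; the result is a state. Otherwise $xx'$ is a tree edge to a fork and $u$ lies beyond it, so we replace $xx'$ by $xu$. This lowers $\Phi$. For D2 both outcomes raise $\Psi$, because $h(xu)=h(xz)+1$.

\emph{D1.} Make the blue edge extra. The core is the leaf.

\emph{D5.} Delete $p_0p_1$ from $S$. If $k>1$, also move the last edge into $\tau$. This saves an extra edge and creates one leaf. The core is $\{p_1,\dots,p_{\max(1,k-1)}\}$.

\emph{D6.} Replace $vp_1$ by the blue edge. The core is $\{p_1\}$.

\emph{D7.} If $vu$ is a red tree edge, replace it by $xu$; the core is $\{u\}$. Otherwise the core is $\{x,v,p\}$. Let $e$ be the blue edge at $p$. If it leads to the side of $v$ in $\tau-vp$, replace $vp$ by $e$. If not, replace $xv,pu$ by $xu,e$.

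\emph{D8.} For the side assignment given by $\tau$, replace the bar by the path from $q$ to $q'$ and its two exits. The core is $\{p_1,\dots,p_m\}$.

\emph{D3 and D4 at depth $0$.} For D3 let $R$ be the set of all red tree edges. For D4 let $R$ be the set of red tree edges joining two forks. We claim that at least $\delta n$ components $K$ of $\tau-R$ avoid $\rho$ and are left by an edge $e_K\in T$, which for D3 is extra. For D4 this holds because $|R|\ge\delta n$ and $T$ is connected. For D3 it holds because the green extra edges form a forest on the components.

At most $\delta n/2$ components are incident with more than $4/\delta$ tree edges. Each other $K$ is the core of a step, whose edges are $e_K$ and the tree edges at $K$. The cycle of $\tau+e_K$ contains an edge $f\in R$ that leaves $K$. Make $e_K$ a tree edge. Make $f$ extra for D3, and absent for D4. \qed
\end{proof}

\subsection{Stable states}

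A \emph{$\kappa$-tail} is a path $x_1\dots x_m$ in which each $x_{i+1}$ is a child of $x_i$, the vertex $x_1$ is not $\rho$, and $x_1$ has at most $\kappa m$ descendants. Let $A$ be a vertex set that avoids $\rho$ and is closed under taking descendants. It keeps these properties as long as the tree edges incident with it stay the same.

An \emph{$(\ell,L)$-cut} for $(\sigma,A)$ is a change such that, for some $m\in[\ell,L]$,
\begin{itemize}
\item it alters at most $\sqrt m$ edges and does not increase the cost;
\item the tree edges incident with $A$ stay the same;
\item the new state has a $\kappa$-tail with $m$ vertices that is disjoint from $A$.
\end{itemize}
The empty change is allowed. The pair $(\sigma,A)$ is \emph{$(\ell,L)$-stable} if it has no $(\ell,L)$-cut and no $L$-change lowers the cost.

\begin{theorem}\label{thm:stable}
There are constants $\kappa\ge1$ and $\gamma>0$ and a computable function $L(\ell)\ge\ell$ with the following property. If $n\ge L(\ell)$, the pair $(\sigma_0,A)$ is $(\ell,L(\ell))$-stable and $|A|\le\gamma n$, then $\sigma_0$ is not poor with respect to any guide.
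\end{theorem}

The proof takes the rest of this subsection. Suppose that $\sigma_0=(S_0,\tau_0)$ is poor, and put $\Gamma=S_0\cup T$. We shall execute steps in parallel rounds. Stability will keep the cost unchanged, so the rounds can go on for ever, which the ranges of $\Phi$ and $\Psi$ forbid.

We use a constant number $J$ of levels, a small constant $\alpha>0$, and integers $b_1<\dots<b_{J+1}$. Put $\kappa=4/\alpha$ and $L(\ell)=2b_{J+1}$. A quantity is \emph{$j$-bounded} if it is bounded in terms of $\eps$, $\Delta$ and $b_j$. We take $b_1$ large compared with $\ell$ and the constants. We take each $b_{j+1}$ large compared with the $j$-bounded quantities that occur below.

\paragraph{Terminals.}
Choose sets $Z_1\supseteq\dots\supseteq Z_{J+1}$ such that
\begin{itemize}
\item $Z_j$ contains $\rho$ and all vertices of degree more than $b_j$ in $S_0$;
\item $Z_j$ is closed under lowest common ancestors in $\tau_0$;
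\item every component of $\tau_0-Z_j$ has at most $b_j$ vertices, and $|Z_j|\le22n/b_j$.
\end{itemize}
Such sets exist. At level $j$, at most $n/b_j$ vertices suffice to split $\tau_0$, and at most $4n/b_j$ vertices have large degree. Take the union over all levels from $j$ on and add $\rho$. The closure at most doubles the size.

The vertices of $Z_j$ are the \emph{$j$-terminals}. Join two of them if their path in $\tau_0$ contains no other one. This defines a tree $\mathcal T_j$ on $Z_j$. A state with $S\subseteq\Gamma$ is \emph{$j$-tame} if its tree $\tau$ defines the same $\mathcal T_j$. A $j$-tame state is also $(j+1)$-tame. Its \emph{$j$-pieces} are the components of $\tau-Z_j$. Each is adjacent in $\tau$ to one or two $j$-terminals, since $\mathcal T_j$ has no triangle.

For each $j$ and each edge of $\mathcal T_j$, take the first and the last $\lceil\alpha b_j\rceil$ vertices of the corresponding path of $\tau_0$, or the whole path if it is shorter. Let $F$ consist of all these vertices and $Z_1$. Then $|F|=O(J\alpha n)$.

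\paragraph{Selecting the steps of a round.}
Each round has a level, and the levels increase strictly. After a round of level $j$, the state will be $j$-tame and have the cost of $\sigma_0$. It will have the same tree edges at $A$ as $\sigma_0$, and no edge with both ends in $F$ will have been altered. We shall also see that no extra edge joins two forks.

A round starts from such a state $\sigma$ with $\delta n$ defects of one type and depth, where $\delta$ is a constant. We thin out the steps of Lemma~\ref{lem:steps} four times.

(i) Let $H\ge5$ be a large constant. The \emph{hubs} are $\rho$ and the vertices of degree more than $H$. Reserve five edges of $S$ at each hub, at $\rho$ the pendant ones. Discard the steps whose core contains an end of a reserved edge. These are at most $6D(4n/H+1)\le\delta_1n/2$ steps. A non-hub has at most $H+\Delta$ edges in $S\cup T$. So we can greedily keep $\delta_2n$ steps whose supports share only hubs, for a constant $\delta_2>0$. Executing one of these steps leaves the others executable. It also preserves the defects that the others leave behind.

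(ii) Discard a step if its support has a non-hub in $F\cup A$, or if it has an edge of $\tau\cup T$ incident with $A$. This removes $O(|F|+\Delta|A|)$ steps, which is at most half of them when $\alpha$ and $\gamma$ are small. By Lemma~\ref{lem:steps}(1), the remaining steps preserve the tree edges at $A$. Each of their cores lies within one piece at every level.

(iii) Let $K_j$ be the smallest subtree of $\tau$ containing $Z_j$. A step is \emph{excluded at level $j$} if its core meets $K_j\setminus K_{j+1}$, or if some vertex of its support lies in the same $(j+1)$-piece as the core but not in the same $j$-piece. The trees $K_j$ are nested, and so are the pieces. Hence a step is excluded at no more than $2D$ levels. Among the next $4D$ unused levels, choose a level $j$ that excludes at most half of the steps, and discard those. This $j$ is the level of the round.

(iv) Declare each $j$-piece a \emph{sender} independently with probability $\frac12$. Keep a step if its core lies in a sender and its support meets no other sender. This has probability at least $2^{-D}$. So some choice of senders keeps at least $\delta'n$ steps, where $\delta'=2^{-D-2}\delta_2$.

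\paragraph{Operations.}
For a sender $X$, start from $\sigma$ and execute, one after the other, the kept steps whose cores lie in $X$. The resulting change is the \emph{operation} of $X$. It alters only edges incident with $X$. Its \emph{contacts} are the vertices outside $X$ in the supports of these steps.

Call the components of the new tree restricted to $X$ the \emph{parts}. If $X$ has one terminal, then $\tau-X$ is connected, and every part hangs from it by one edge. If $X$ has two terminals, then $\tau-X$ has two components. One part joins them by two edges, and every other part hangs by one edge. The operation is \emph{tame} if $X$ has one terminal, or if the joining part is attached at the two terminals of $X$. A tame operation preserves $j$-tameness.

The \emph{certificate} of the operation consists of
\begin{itemize}
\item all edges of $\Gamma$ incident with $X$ or with a non-hub contact;
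\item the reserved edges of the contacts that are hubs;
\item for each contact, a path of $\tau$ from it to a $j$-terminal that avoids $X$ and contains no other $j$-terminal.
\end{itemize}
By (i) and (iv), no operation alters an edge in the certificate of another operation of the same round.

\begin{lemma}\label{lem:transfer}
Let $\sigma'$ be a $j$-tame state that agrees with $\sigma$ on the certificate of an operation. Then the same alterations turn $\sigma'$ into a state, with the same change of cost. If the operation is tame, this state is $j$-tame.
\end{lemma}
\begin{proof}
The set $X$ is a $j$-piece of $\sigma'$, with the same terminals. Which terminals lie in which component of $\tau'-X$ is determined by $\mathcal T_j$. Each contact lies in the component of the terminal at the end of its path. So the parts are attached to these components in the same way as for $\sigma$, and we obtain a spanning tree. Every vertex whose degree changes either has the same degree in $\sigma$ and $\sigma'$, or keeps five edges in both. \qed
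\end{proof}

If all operations are tame, the round applies all of them. Lemma~\ref{lem:transfer} shows that this is possible.

In a round whose senders have at most $B$ vertices, a vertex other than $\rho$ gains at most $\Delta+2$ tree edges. So a piece of a higher level grows by a factor of at most $1+(\Delta+2)B$. By induction, the senders of a round of level $j$ have $j$-bounded size, and so do the other $j$-pieces. Vertices outside $Z_j$ have degree at most $b_j+\Delta$ in $\Gamma$, and non-hub contacts lie outside $Z_1$. Hence certificates have $j$-bounded size too.

\begin{lemma}\label{lem:replay}
Suppose that all operations so far were tame and kept the cost, and that the last round had level $j$. For every $Y\subseteq\Gamma$, some set of at most $k|Y|$ of these operations can be applied to $\sigma_0$, in their original order, where $k$ is $j$-bounded. The result is a $j$-tame state of cost $c(\sigma_0)$ that agrees with the current state on $Y$.
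\end{lemma}
\begin{proof}
Use induction on the number of rounds. At most $|Y|$ operations of the last round alter an edge of $Y$. Add their certificates to $Y$, and apply the induction hypothesis to the earlier rounds. Then apply these operations, using Lemma~\ref{lem:transfer}. \qed
\end{proof}

\begin{lemma}\label{lem:tame}
Every operation is tame and keeps the cost. In no state of the sequence does an extra edge join two forks.
\end{lemma}
\begin{proof}
Use induction on the rounds. If an extra edge joins two forks, apply Lemma~\ref{lem:replay} to this edge and two further edges at each of its ends, and then delete it. If an operation lowers the cost, apply Lemma~\ref{lem:replay} to its certificate, and then Lemma~\ref{lem:transfer}. In both cases an $L(\ell)$-change lowers the cost of $\sigma_0$, contrary to stability.

Suppose that the operation of a sender $X$, with terminals $z,z'$, is not tame. We construct a cut for $(\sigma_0,A)$.

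The operation removes an edge from the path of $\tau$ between $z$ and $z'$. So a core contains a vertex of this path. By (iii), that vertex lies in $K_{j+1}$. Hence there is an edge $aa'$ of $\mathcal T_{j+1}$ whose path visits $a,z,z',a'$ in this order, in every $j$-tame state.

The path of $\tau_0$ between $z$ and $z'$ is not contained in $F$. Otherwise it would still be present, whereas cores avoid $F$. By the definition of $F$, it follows that
\begin{equation}\label{eq:far}
\mathrm{dist}_{\tau_0}(a,z),\ \mathrm{dist}_{\tau_0}(z',a')\ \ge\ \alpha b_{j+1}-b_j-1 .
\end{equation}
In particular, $z$ and $z'$ lie in the $(j+1)$-piece $N$ of $\sigma$ that contains $X$. By (iii), no contact lies in $N$. So the edges from $X$ to $z$ and $z'$ are not altered. By symmetry, assume that on the side of $z'$ the joining part is attached at a vertex other than $z'$.

Apply Lemma~\ref{lem:replay} to the certificate of the operation, and let $\sigma'=(S',\tau')$ be the result. Let $B$ be the total size of the senders used; it is $j$-bounded. Let $y$ be the terminal just before $a'$ on the path of $\mathcal T_j$ from $z'$ to $a'$. By (\ref{eq:far}), $y\ne z'$. Let $e=x_1y$ be the last edge of the path of $\tau'$ from $z'$ to $y$. Let $W$ be the component of $\tau'-X-e$ that contains $z'$.

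The set $W$ lies in the $(j+1)$-piece of $\sigma'$ that contains $X$. This piece has at most $b_{j+1}+B$ vertices, because a tame operation moves only vertices of its sender between pieces.

No contact lies in $W$. Indeed, its certificate path would end at $y$ or at a $j$-terminal in $W$. These terminals lie in $N$, since $\mathcal T_j$ determines which $j$-terminals share a $(j+1)$-piece. The contact would then lie in $N$ as well.

Now apply the operation to $\sigma'$. The part $X_0$ attached to $z'$ is not the joining part. So $e$ is the only tree edge that leaves $W\cup X_0$. As $\rho\notin W\cup X_0$, this set consists of the descendants of $x_1$, and it has at most $2b_{j+1}$ vertices. A tame operation reroutes a path between terminals only inside its sender. So by (\ref{eq:far}), the number $m$ of vertices on the path from $x_1$ to $z'$ satisfies
\[ m\ \ge\ \alpha b_{j+1}-2b_j-3-B\ \ge\ \alpha b_{j+1}/2 . \]
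This path is therefore a $\kappa$-tail, and $\ell\le m\le L(\ell)$.

Follow the old path from $z'$ through $X$ up to the first removed edge. We reach a vertex of $X_0$ at which a tree edge was altered, so this vertex is not in $A$. It is a descendant of every vertex of the tail. Hence the tail is disjoint from $A$.

In total we have altered a $j$-bounded number of edges of $\sigma_0$, and thus at most $\sqrt m$. We have kept the cost and the tree edges at $A$. This is an $(\ell,L(\ell))$-cut, contrary to stability. \qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:stable}]
By Lemma~\ref{lem:tame}, all states of the sequence have the same cost, so all are poor. We group the rounds into phases. A phase starts with the $\delta_0n$ defects of Theorem~\ref{thm:defects}.

If they have type D1 or D2, one round raises $\Psi$ by at least $\delta'n$. If they have another type and depth $0$, one round lowers $\Phi$ by at least $\delta'n$. If they have depth $t\ge1$, one round either lowers $\Phi$ by at least $\delta'n/2$ or leaves $\delta'n/2$ defects of depth $t-1$. In the latter case the phase continues with these defects.

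So there is a constant $\delta^*>0$ such that every phase has at most three rounds and lowers $\Phi$ or raises $\Psi$ by at least $\delta^*n$. Since $\Phi$ never increases, at most $3/\delta^*$ phases lower $\Phi$ by that much. At most $M/\delta^*$ consecutive phases are of the other kind. The number of rounds is therefore bounded by a constant, although a new phase can always be started as long as unused levels remain.

The constants $\delta_1,\delta_2,\delta',\delta^*,D,H$ do not depend on $J$, $\alpha$, $\gamma$ or the $b_j$. So we first choose $J$ large enough for more rounds than this bound. We then choose $\alpha$ and $\gamma$ as required in (ii), and finally the $b_j$. This gives a contradiction. \qed
\end{proof}

\subsection{Assembling the algorithm}\label{sec:assemble}

It remains to find a stable pair in which $A$ is small. Put $s=\lceil3\kappa/\gamma\rceil$, and define
\[ \ell_1=200,\qquad L_i=L(\ell_i),\qquad \ell_{i+1}=\lceil8s\kappa L_i\rceil^2 . \]
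Rooted graphs with fewer than $L_s$ vertices are solved exactly. For the others we run Algorithm~\ref{alg}. The $i$-th pass of its outer loop is called \emph{stage $i$}.

\begin{algorithm}
\caption{RootedTree$(G)$.}\label{alg}
\begin{algorithmic}[1]
\REQUIRE A rooted graph $G$.
\ENSURE A spanning tree of $G$.
\STATE Choose a spanning tree $\tau$ and put $\sigma\leftarrow(\tau,\tau)$.
\FOR{$i=1,\dots,s$}
\STATE $A\leftarrow\emptyset$.
\WHILE{$(\sigma,A)$ has an $(\ell_i,L_i)$-cut}
\STATE Apply it, and add to $A$ all descendants of the first vertex of its tail.
\ENDWHILE
\STATE If an $L_i$-change lowers the cost, apply it and restart the outer loop with $i=1$.
\ENDFOR
\STATE Return the tree obtained from $\sigma$ by Lemma~\ref{lem:tree}.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:alg}
RootedTree runs in polynomial time. For every guide $T$, it returns a tree with at least $\frac9{10}i(T)-\eps n$ internal vertices.
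\end{lemma}
\begin{proof}
The cost never increases, so there are at most $n$ restarts. Each cut enlarges $A$. Cuts and improving changes have bounded size and are found by enumeration. So the time is polynomial.

Consider the last run through the $s$ stages. Each stage $i$ ends with an $(\ell_i,L_i)$-stable pair $(\sigma_i,A_i)$. The tails of this stage are disjoint. If they have $t_i$ vertices in total, then $|A_i|\le\kappa t_i$, and the stage alters at most $n/\sqrt{\ell_i}$ edges.

In $\sigma_i$, the upper halves of these tails provide at least $t_i/2$ vertices whose number of descendants lies in $I_i=[\ell_i/2,\kappa L_i]$. Such a vertex keeps its descendants unless one of them is an end of an edge that is altered later. The later stages alter at most $2n/\sqrt{\ell_{i+1}}\le n/(4s\kappa L_i)$ edges. Each end of such an edge affects at most $\kappa L_i$ of our vertices. So in the final tree at least $t_i/2-n/(2s)$ vertices have their number of descendants in $I_i$.

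The intervals $I_i$ are disjoint, which gives $\sum_it_i\le3n$. Hence $|A_i|\le3\kappa n/s\le\gamma n$ for some $i$. By Theorem~\ref{thm:stable}, $\sigma_i$ is not poor. The final state costs no more than $\sigma_i$, and Lemma~\ref{lem:tree} completes the proof. \qed
\end{proof}

\begin{theorem}\label{thm:main}
For every fixed $\eps>0$, MIST on undirected simple graphs can be approximated to a performance ratio $\frac{10}{9}+\eps$ in deterministic polynomial time.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:kernel}, and by solving small instances exactly, we may assume that $\opt(G)\ge n/4$ and $n\ge8/\eps$. Take $\Delta=2+\lceil1/\eps\rceil$, and run RootedTree on the graph of Lemma~\ref{lem:root}. The resulting spanning tree of $G$ has at least
\[ \tfrac9{10}\big(\opt(G)-2-2\eps n\big)-\eps(n+5)-1\ \ge\ \tfrac9{10}\opt(G)-4\eps n\ \ge\ \big(\tfrac9{10}-16\eps\big)\opt(G) \]
internal vertices. Rescaling $\eps$ gives the theorem. \qed
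\end{proof}

\subsection{An example}

The constant $\frac{10}{9}$ cannot be lowered for RootedTree, however deep the search. Our example is modelled on Zhong's lower bound for $(1,2)$-TSP \cite{Zhong}.

Take a connected $4$-regular graph with $N$ vertices and girth more than $L_s$. An Euler tour passes each vertex twice. For each passage take a $5$-cycle. Call two adjacent vertices of it its \emph{ports}, and the vertex adjacent to neither its \emph{apex}. Join consecutive passages by a \emph{tour edge} between ports, using each port once. Join the two apexes that belong to the same vertex, thereby forming a \emph{block} of ten vertices. Finally add a root adjacent to all these $10N$ vertices and to five new leaves.

Following the Euler tour gives a Hamilton path of the $10N$ vertices, and thus a guide with $10N$ internal vertices. Let the algorithm start from the tree in which each block is a path, attached to the root at one end. This tree has $9N+1$ internal vertices and cost $N+5$.

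After at most $\sqrt m$ alterations, a tree path avoiding the root has at most $10(\sqrt m+1)$ vertices. This is less than $m$ for $m\ge200$, so there is no cut.

Now consider any $L_s$-change, and let $T'$ be the tree that Lemma~\ref{lem:tree} gives for the new state. Keeping one child edge of every internal vertex other than the root covers the blocks by paths, one for each leaf of $T'$ in the blocks. By the girth, the tour edges in this cover form a forest on the blocks. A Hamilton path of a block ends at neighbours of the two apexes, and these are not ports. So the cover induces at least two paths in every block that meets one of its tour edges. A component of the forest with $t\ge2$ blocks thus needs at least $2t-(t-1)$ paths, and an isolated block needs one. Hence $T'$ has at least $N+5$ leaves, and the cost has not decreased.

The algorithm returns its initial tree, and the ratio $10N/(9N+1)$ tends to $\frac{10}{9}$.

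\section{Consequences for path covers and $(1,2)$-TSP}\label{sec:cons}

Maximum Path Cover asks for vertex disjoint paths with the largest total number of edges. In $(1,2)$-TSP, every edge of a complete graph has weight $1$ or $2$, and a Hamilton cycle of minimum weight is sought. Li and Zhu \cite{LZ} used the following two reductions to prove hardness. We use them to transfer Theorem~\ref{thm:main}.

\begin{theorem}
For every fixed $\eps>0$, Maximum Path Cover can be approximated to $\frac{10}{9}+\eps$, and $(1,2)$-TSP to $\frac{11}{10}+\eps$, in deterministic polynomial time.
\end{theorem}
\begin{proof}
Let a maximum path cover of $G$ have $p$ edges. Add a new vertex adjacent to all others. Joining it to one end of each path gives a spanning tree with at least $p$ internal vertices. Conversely, root a spanning tree $T'$ at the new vertex, and keep one child edge of every other internal vertex. This gives a path cover of $G$ with at least $i(T')-1$ edges. Theorem~\ref{thm:main} therefore yields at least $(\frac9{10}-\eps)p-1$ edges. This is at least $(\frac9{10}-2\eps)p$ unless $p<1/\eps$, and in that case we solve the instance by enumeration.

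For $(1,2)$-TSP on $n$ vertices, let $w\ge n$ be the optimal weight, and apply this result to the edges of weight $1$. An optimal tour shows that $p\ge2n-w-1$. A path cover with $p'$ edges extends to a tour of weight at most $2n-p'$. Since $p\le n$, our tour has weight at most
\[ 2n-p+\big(\tfrac1{10}+2\eps\big)p\ \le\ w+1+\big(\tfrac1{10}+2\eps\big)w . \]
This is at most $(\frac{11}{10}+3\eps)w$ for $n\ge1/\eps$, and smaller instances are solved exactly. Rescale $\eps$. \qed
\end{proof}

\section{Conclusion}\label{sec:concl}

We have shown that MIST can be approximated to $\frac{10}{9}+\eps$, and that $\frac{10}{9}$ is the exact limit of our local search. We have not determined the approximation threshold of MIST itself, since the example says nothing about other algorithms. A smaller ratio would also give a ratio below $\frac{11}{10}$ for $(1,2)$-TSP, which is the known barrier for $k$-Opt. It remains open whether $\eps$ can be removed, whether a ratio near $\frac{10}{9}$ can be reached in a practical running time, and whether the method extends to vertex weights.

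\begin{thebibliography}{16}

\bibitem{AMP} A. Adamaszek, M. Mnich, K. Paluch.
New approximation algorithms for (1,2)-TSP. ICALP 2018.

\bibitem{BK} P. Berman, M. Karpinski.
8/7-approximation algorithm for (1,2)-TSP. SODA 2006, 641--648.

\bibitem{CHW} Z.-Z. Chen, Y. Harada, L. Wang.
An approximation algorithm for maximum internal spanning tree. arXiv:1608.00196 (2016).

\bibitem{CLWCW} Z.-Z. Chen, G. Lin, L. Wang, Y. Chen, D. Wang.
Approximation algorithms for the maximum weight internal spanning tree problem. Algorithmica {\bfseries 81} (2019) 4167--4199.

\bibitem{FGST} F. V. Fomin, S. Gaspers, S. Saurabh, S. Thomass\'e.
A linear vertex kernel for maximum internal spanning tree. JCSS {\bfseries 79} (2013) 1--6; arXiv:0907.3208.

\bibitem{KS} M. Knauer, J. Spoerhase.
Better approximation algorithms for the maximum internal spanning tree problem. WADS 2009, LNCS {\bfseries 5664}.

\bibitem{LCCW} W. Li, Y. Cao, J. Chen, J. Wang.
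Deeper local search for parameterized and approximation algorithms for maximum internal spanning tree. Information and Computation {\bfseries 252} (2017) 187--200.

\bibitem{LZ} X. Li, D. Zhu.
A $\frac43$-approximation algorithm for finding a spanning tree to maximize its internal vertices. arXiv:1409.3700 (2014).

\bibitem{NT} T. Noguchi, T. Terao.
A simple PTAS for square-free 2-matching. arXiv:2612.02081 (2026).

\bibitem{PY} C. H. Papadimitriou, M. Yannakakis.
The traveling salesman problem with distances one and two. Math. Oper. Res. {\bfseries 18(1)} (1993) 1--11.

\bibitem{PS} E. Prieto, C. Sloper.
Either/or: using vertex cover structure in designing FPT-algorithms, the case of $k$-internal spanning tree. WADS 2003, LNCS {\bfseries 2748}, 474--483.

\bibitem{Sal} G. Salamon.
Approximating the maximum internal spanning tree problem. Theoretical Computer Science {\bfseries 410(50)} (2009) 5273--5284.

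\bibitem{SW} G. Salamon, G. Wiener.
On finding spanning trees with few leaves. Information Processing Letters {\bfseries 105(5)} (2008) 164--169.

\bibitem{ZZ} Z. Zhang, A. Zhang.
Improved approximation algorithms for two spanning tree problems. arXiv:2612.16418 (2026).

\bibitem{Zhong} X. Zhong.
On the approximation ratio of the $k$-Opt and Lin-Kernighan algorithm. arXiv:1909.12755 (2019).

\end{thebibliography}
\end{document}
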